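\documentclass[11pt]{article}
\usepackage[a4paper,centering,vscale=0.78,hscale=0.74]{geometry}
\usepackage{mathtools,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\sU}{\mathsf{U}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
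\newcommand{\step}[1]{\smallskip\par\noindent\textsc{Step #1.}}

\title{Dissipative SPDEs with space-time white noise:\\
a classification of the limits in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine all stationary continuum limits of the two-dimensional
  stochastic heat equation with additive space-time white noise and
  maximal monotone drift. On the lattice of mesh $1/n$ the drift may be
  any maximal monotone graph, with no condition on its growth,
  continuity, symmetry, or dependence on $n$. After centering, the
  stationary solutions are tight, and every limit is either zero or the
  Langevin dynamics of a H{\o}egh-Krohn model. The limiting drift obeys
  a formula of L\'evy--Khintchine type: it is an affine function plus a
  mixture of subcritical and critical Gaussian multiplicative chaoses.
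  Every such drift occurs. The main tool is a representation theorem
  without moment assumptions: a finite random measure that is a local
  and translation covariant function of the free field is a mixture of
  multiplicative chaoses.
\end{abstract}

\section{Introduction}
This paper is about the meaning that can be given to the equation
\begin{equation}\label{eq:0}
  du+Au\,dt+\beta(u)\,dt\ni\sqrt2\,dW
\end{equation}
on the torus $\T=\R^2/\mathbb Z^2$. Here $A=1-\Delta$, $\beta$ is a
maximal monotone graph in $\R\times\R$, and $W$ is a cylindrical Wiener
process on $L^2(\T)$, so that the noise is white in space and time.

For Hilbert--Schmidt noise, Marinelli and Scarpa \cite{MS} proved
well-posedness of such equations on bounded domains of any dimension,
for every everywhere defined $\beta$ with even potential. They name
Euclidean field theory as a source of rapidly growing drifts. They also
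point out that white noise, which is the noise of field theory, is
beyond their method, and probably beyond other methods when $\beta$ is
so general. In dimension one solutions are functions, and comparison
arguments can handle even reflection \cite{NP}. In dimension two the
solution of the linear equation is a distribution, and $\beta(u)$ is
undefined. One has to regularize the equation and allow $\beta$ to
depend on the regularization. The general problem for \eqref{eq:0} is
therefore to find all the objects that can be obtained in this way.

We solve this problem for stationary solutions and lattice
regularization. Let $\beta_n$ be \emph{any} sequence of maximal monotone
graphs, and let $u_n$ be the stationary solution of \eqref{eq:0} with
drift $\beta_n$ on the lattice of mesh $1/n$. We show that every limit
point of $u_n-\E u_n$ either vanishes or solves
\begin{equation}\label{eq:LK}
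  du+\Bigl(Au+h+\Lambda(\{0\})\,u+\int_{0<|\alpha|\le\sqrt{8\pi}}
  \frac{\wick{e^{\alpha u}}-1_{\{|\alpha|\le1\}}}{\alpha}\,
  \Lambda(d\alpha)\Bigr)dt=\sqrt2\,dW
\end{equation}
for a constant $h$ and a positive measure $\Lambda$. The symbol
$\wick{e^{\alpha u}}$ stands for Gaussian multiplicative chaos, and for
the critical chaos if $\alpha^2=8\pi$. We also determine exactly which
measures $\Lambda$ occur. Thus monotonicity alone forces a nontrivial
interaction to be of the type introduced by H{\o}egh-Krohn
\cite{HK,AHK}.

Earlier work on \eqref{eq:0} in two dimensions deals with particular
nonlinearities. Hairer, Ryser and Weber \cite{HRW} showed that the
cubic equation without renormalization has a trivial limit. The Wick
renormalization of Da~Prato and Debussche \cite{DPD} gives a nontrivial
one, but destroys monotonicity. A single exponential was treated by
Garban \cite{Ga}, by Oh, Robert and Wang \cite{ORW}, and, for all
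$\alpha^2<8\pi$, by Hoshino, Kawabi and Kusuoka \cite{HKK}. Mixtures of
exponentials are studied in \cite{KN,L1}, and the sinh-Gordon measure
in infinite volume in \cite{BDV,ABBD}. In all these papers the form of
the interaction is prescribed. Weak universality theorems, such as
\cite{HQ,FG}, allow general nonlinearities, but under regularity and
growth conditions and with a prescribed small coupling. We know of no
previous result for arbitrary sequences of monotone graphs.

The proof rests on a second classification, Theorem~\ref{th:local}:
every finite random measure that depends locally and covariantly on the
free field is a mixture of chaoses. Many specific measures of this kind
have been identified as chaoses. The closest results are those of
Biskup and Louidor \cite{BL1,BL2} on intermediate and extremal level
sets; see also \cite{BDZ}. Shamov \cite{Sh} characterizes the
subcritical chaos, assuming a finite first moment and the rule
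$M(\phi+g)=e^{\alpha g}M(\phi)$. We assume neither. The analogue on
trees is the description of the fixed points of the smoothing transform
\cite{DL}, and our strategy of truncating at a barrier and then
identifying conditional expectations has a counterpart in the work of
Alsmeyer and Mallein \cite{AM}. The barrier and second moment
techniques come from the theory of branching processes and of
multiplicative chaos \cite{DRSV,Be}.

The results are stated in Section~\ref{sec:res} and illustrated in
Section~\ref{sec:ex}. Section~\ref{sec:prel} collects known tools, and
Section~\ref{sec:local} proves the representation theorem. For the main
theorem we cut the potential of $\beta_n$ at heights $\pm c\log n$. In
Section~\ref{sec:pot} we find the limits of the two kinds of pieces:
the tails by the representation theorem, and the central part by a
Hermite expansion. This requires bounds on the pieces, although nothing
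is assumed about $\beta_n$. Section~\ref{sec:apriori} derives them from
the sole fact that the limit is not deterministic.
Section~\ref{sec:pf} assembles these results and passes from invariant
measures to dynamics.

\section{Main results}\label{sec:res}
\subsection{Notation}
Throughout, $n$ runs over the powers of $2$ and
$\T_n=(n^{-1}\mathbb Z/\mathbb Z)^2\subset\T$. For functions on $\T_n$
and $B\subset\T$ we write
\[
  \int_Bf=n^{-2}\sum_{x\in B\cap\T_n}f(x),\qquad
  \bar f=\int f=\int_\T f,\qquad \ip fg=\int fg,
\]
and we use the same symbols on $\T$. We identify $f$ with
$n^{-2}\sum_xf(x)\delta_x\in H^{-2}:=H^{-2}(\T)$. The $L^2$ gradient of
a functional $F$ is denoted by $DF$.

Let $A_n=1-\Delta_n$, where $\Delta_n$ is the nearest neighbour
Laplacian of mesh $1/n$. Let $G_n$ and $G$ be the convolution kernels of
$A_n^{-1}$ and $A^{-1}$, and $P_n$ and $P$ the centered Gaussian
measures with these covariances. The measure $P$ is the free field. We
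set
\[
  T=T_n:=G_n(0)=\frac1{2\pi}\log n+O(1),\qquad
  p_t(s):=(2\pi t)^{-1/2}e^{-s^2/2t}.
\]
Recall that $\int G_n=1$, that
$0\le G_n(x)\le C-\frac1{2\pi}\log(|x|+1/n)$, and that $G_n\to G$
locally uniformly away from $0$. Positive constants $c$, $C$ never
depend on $n$.

\subsection{Assumptions}
\noindent\textbf{Assumption A.} For every $n$, $\beta_n=\partial j_n$ is
a maximal monotone graph in $\R\times\R$ whose domain is not a single
point.
\smallskip

The system of stochastic differential inclusions
\begin{equation}\label{eq:n}
  du_n+A_nu_n\,dt+\beta_n(u_n)\,dt\ni\sqrt2\,dW_n,
\end{equation}
with $W_n$ a cylindrical Wiener process on $L^2(\T_n)$, is then well
posed \cite{Ce}. It is reversible with respect to
\[
  \nu_n(d\phi)\propto\exp\Bigl(-\int j_n(\phi)\Bigr)P_n(d\phi),
\]
and $u_n$ will denote its stationary solution.

\smallskip
\noindent\textbf{Assumption B.} The numbers $a_n=\E u_n(t,x)$ are
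bounded.
\smallskip

This is only a normalization, since $u_n-a_n$ solves \eqref{eq:n} with
the graph $\beta_n(\cdot+a_n)+a_n$.

\subsection{The limit equations}
Let $\alpha_c=\sqrt{8\pi}$, let $\phi$ have law $P$, and let
$\phi_\varepsilon$ be its convolution with a smooth compactly supported
mollifier. The multiplicative chaos $M_\alpha=M_\alpha(\phi)$ is the
limit in probability of the measures
$\exp(\alpha\phi_\varepsilon-\frac{\alpha^2}2\E\phi_\varepsilon^2)\,dx$
if $|\alpha|<\alpha_c$, and of the same measures multiplied by
$\sqrt{\log(1/\varepsilon)}$ if $|\alpha|=\alpha_c$. In particular,
$M_0$ is Lebesgue measure.

\begin{defi}
  A positive Borel measure $\Lambda$ on $[-\alpha_c,\alpha_c]$ is
  \emph{admissible} if
  \[
    \int(\alpha_c-|\alpha|)\,\Lambda(d\alpha)
    +\Lambda(\{-\alpha_c,\alpha_c\})<\infty.
  \]
\end{defi}

Put $V_0=\frac12\int\wick{\phi^2}$, $\cB_0=\phi$ and, for $\alpha\ne0$,
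\[
  V_\alpha=\frac{M_\alpha(\T)-(1+\alpha\bar\phi)1_{\{|\alpha|\le1\}}}
  {\alpha^2},\qquad
  \cB_\alpha=\frac{M_\alpha-1_{\{|\alpha|\le1\}}}{\alpha}.
\]
For $h\in\R$ and admissible $\Lambda$ define
\[
  U_{h,\Lambda}=h\bar\phi+\int V_\alpha\,\Lambda(d\alpha),\qquad
  \cB_{h,\Lambda}=h+\int\cB_\alpha\,\Lambda(d\alpha),\qquad
  \nu_{h,\Lambda}\propto e^{-U_{h,\Lambda}}P.
\]
Let $\cC$ be the set of $C_b^\infty$ functions of finitely many Fourier
coefficients of $\phi$. Lemma~\ref{lm:limit} below shows that
$\nu_{h,\Lambda}$ is well defined, and that its logarithmic derivative
in a smooth direction $g$ is the square integrable function
$-\ip{A\phi+\cB_{h,\Lambda}(\phi)}g$. Hence the form
$\int\|DF\|_{L^2}^2\,d\nu_{h,\Lambda}$, $F\in\cC$, is closable. We
denote by $u_{h,\Lambda}$ the stationary diffusion associated with its
closure. By \cite{AR} it is a probabilistically weak solution of
\[
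  du+Au\,dt+\cB_{h,\Lambda}(u)\,dt=\sqrt2\,dW,
\]
tested against trigonometric polynomials. This is equation
\eqref{eq:LK}.

\subsection{The classification results}
\begin{thm}\label{th:main}
  Under Assumptions A and B, the laws of $u_n$ are relatively compact
  on $C([0,\infty);H^{-2})$. Every limit point is the law of a
  deterministic constant, or of $u_{h,\Lambda}$ for some $h\in\R$ and
  some admissible $\Lambda$.

  Conversely, for every such pair $(h,\Lambda)$ there are graphs
  $\beta_n$ satisfying Assumptions A and B for which $u_n$ converges in
  law to $u_{h,\Lambda}$. Different pairs give different laws.
\end{thm}

\begin{thm}\label{th:local}
  Let $\phi\mapsto\mu(\phi)$ be a measurable map into the finite
  positive Borel measures on $\T$. Assume that, up to $P$-null sets,
  \begin{itemize}
  \item[\emph{(i)}] $\mu(\phi)(O)$ is a function of $\phi|_O$, for
    every open set $O$;
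  \item[\emph{(ii)}] $\mu(\phi)(\cdot+z)=\mu(\phi(\cdot+z))$, for every
    $z\in\T$.
  \end{itemize}
  Then $\mu=\int M_\alpha\,\Lambda(d\alpha)$ $P$-almost surely, for a
  deterministic admissible measure $\Lambda$.
\end{thm}

\section{Examples and remarks}\label{sec:ex}
\begin{ex}[A single jump]
  Fix $|\alpha|<1$ and $\lambda>0$. Let $\beta_n$ be piecewise constant,
  with one jump of size $\lambda/p_T(\alpha T)$ at the point $\alpha T$,
  and with $\int\beta_np_T=0$. By Lemma~\ref{lm:bulk} and
  Proposition~\ref{prop:dyn}, $u_n$ converges to
  $u_{0,\lambda\delta_\alpha}$. For $\alpha=0$ this says that the drift
  $\lambda\sqrt{\pi T/2}\,\operatorname{sgn}u$ turns into $\lambda u$.
  For $\alpha\ne0$ a bounded step function turns into an exponential.
\end{ex}

\begin{ex}[No renormalization]
  Let $\beta_n=\beta$ be a fixed everywhere defined graph with even
  potential, as in \cite{MS}, and assume that $\beta(s)/s\to\infty$.
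  Then $\int_{|s|\le\sqrt T}p_T\,d\beta\to\infty$, and the same holds
  for sufficiently accurate smooth odd approximations of $\beta$. This
  violates \eqref{eq:apriori} along every subsequence, so $u_n\to0$.
  Triviality of the kind found in \cite{HRW} thus holds for all these
  drifts.
\end{ex}

\begin{rmk}
  Positivity is essential in Theorem~\ref{th:local}, since the Wick
  powers are local and covariant. In dimension one the corresponding
  measures are mixtures of local times, indexed by the value of the
  field. In dimension two the value is replaced by the thickness
  $\alpha$, the rate at which local averages diverge.
\end{rmk}

\begin{rmk}
  Theorem~\ref{th:main} concerns convergence in law of stationary
  solutions. We do not prove pathwise uniqueness for \eqref{eq:LK}, and
  we do not treat multiplicative noise or higher dimensions. The part
  of $\Lambda$ produced by the tails of $\beta_n$ is obtained by
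  compactness, not by an explicit formula.
\end{rmk}

\section{Preliminaries}\label{sec:prel}
\subsection{Convex Gibbs measures}
Let $\beta=j'$ be smooth and nondecreasing, with bounded derivatives,
and let $\nu\propto\exp(-\int j(\phi))P_n$. Let $\cA$ be the
self-adjoint operator on $L^2(\nu;L^2(\T_n))$ with quadratic form
\[
  \E_\nu\bigl[\|D\omega\|^2_{L^2(\T_n\times\T_n)}
  +\ip{A_n\omega}\omega+\ip{\beta'(\phi)\omega}\omega\bigr].
\]
We use the Helffer--Sj\"ostrand formula and its random walk
representation \cite{HS,DGI} in the following form.
\begin{itemize}
\item[(a)] $\Cov_\nu(F,F')=\E_\nu\ip{DF}{\cA^{-1}DF'}$ for $F$, $F'$ in
  the Sobolev space $W^{1,2}(\nu)$. The operator $\cA^{-1}$ preserves
  positivity, and $\cA^{-1}(1+\beta'(\phi))=1$.
\item[(b)] $0\le\Cov_\nu(\phi(x),\phi(y))\le G_n(x-y)$. The same holds
  after tilting $\nu$ by $e^{\ip f\phi}$, for any $f$.
\item[(c)] The function $m(s):=\E_\nu[\bar\phi\mid\phi(0)=s]$ satisfies
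  $0\le m'\le1/T$.
\end{itemize}
To obtain (c), note that
$m'(s)=n^{-2}+\sum_{z\sim0}\Cov_\nu(\bar\phi,\phi(z)\mid\phi(0)=s)$. By
the version of (b) with a boundary condition at $0$, this lies between
$0$ and its value for $P_n$, which is $1/T$. By approximation, (b) and
(c) hold for every nondecreasing Lipschitz $\beta$. They imply that, if
$\nu^\alpha\propto e^{\alpha\phi(0)}\nu$, then
\begin{equation}\label{eq:mconc}
  \bigl|\E_{\nu^\alpha}\bar\phi
  -m\bigl(\E_{\nu^\alpha}\phi(0)\bigr)\bigr|\le T^{-1/2}.
\end{equation}

We also use Pr\'ekopa's theorem, that marginals of log-concave functions
are log-concave, and two facts about a convex function $F$ of a Gaussian
vector. First, with the gradient measured in the Cameron--Martin norm,
\begin{equation}\label{eq:Tal}
  \log\E e^{-(F-\E F)}\le\tfrac12\E|\nabla F|^2.
\end{equation}
This follows from the Gibbs variational principle, Talagrand's transport
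inequality \cite{Ta}, and $F(x)-F(y)\le|\nabla F(x)||x-y|$. Second,
$s\mapsto\Phi^{-1}(\P(F\le s))$ is concave, where $\Phi$ is the normal
distribution function. This is Ehrhard's inequality \cite{Eh}.

\subsection{Gaussian multiplicative chaos}\label{ssec:gmc}
We refer to \cite{Be,Sh} for the subcritical and to \cite{DRSV,JSW,Po}
for the critical theory. For $|\alpha|\le\alpha_c$ the measure
$M_\alpha$ is almost surely finite, nonzero and without atoms, and
$M_\alpha(\phi+g)=e^{\alpha g}M_\alpha(\phi)$ for smooth $g$. For
$|\alpha|<\alpha_c$ the approximations of $M_\alpha(\T)$ converge in
$L^1$, and $\alpha\mapsto M_\alpha(\T)$ is continuous in $L^1$. As
$\alpha\to\pm\alpha_c$, $M_\alpha(\T)/(\alpha_c-|\alpha|)$ converges in
probability to a positive multiple of $M_{\pm\alpha_c}(\T)$
\cite{APS,Po}. For $|\alpha|\le1$,
\begin{equation}\label{eq:Vseries}
  V_\alpha=\sum_{k\ge2}\frac{\alpha^{k-2}}{k!}\int\wick{\phi^k}.
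\end{equation}
Since $\int G^k\le Ck!\,(4\pi)^{-k}$, hypercontractivity shows that this
series, and the analogous one for $\ip{\cB_\alpha}g$, converge in
$L^4(P)$ uniformly in $|\alpha|\le1$.

Fix a radial $\kappa\in C_c^\infty(\R^2)$ supported in $\{|x|\le1/4\}$,
with $\kappa(0)=1$ and $\kappa,\hat\kappa\ge0$. Let $(X_t)_{t\ge0}$ be
the centered Gaussian field on $\T$ with
\[
  \E X_t(x)X_s(y)=\int_0^{t\wedge s}\kappa(e^r(x-y))\,dr,
\]
let $(\cF_t)$ be its filtration, and put $X=\lim_tX_t$. Each $X_t$ is
smooth and $t\mapsto X_t(x)$ is a Brownian motion. The process
$(X_s-X_t)_{s\ge t}$ is independent of $\cF_t$ and has range of
dependence $e^{-t}/4$. The $k$-th Fourier coefficient of $X-X_t$ has
variance
\begin{equation}\label{eq:CM}
  \int_t^\infty e^{-2r}\hat\kappa(e^{-r}k)\,dr\asymp(e^{2t}+|k|^2)^{-1}.
\end{equation}
For fixed $t$ this equals $2\pi\hat G(k)(1+O(|k|^{-2}))$. By Kakutani's
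theorem, the law of $(X-X_t)/\sqrt{2\pi}$ is equivalent to $P$. In
particular $M_\alpha$ can be evaluated at $\phi=X/\sqrt{2\pi}$.

For $q>0$ and $\gamma\in[0,2]$ consider the measure-valued martingale
\[
  Z_r^{q,\gamma}(dx)=1_{\{X_s(x)<2s+q\ \forall s\le r\}}\,
  e^{\gamma X_r(x)-\gamma^2r/2}\,
  \frac{1-e^{-2(2-\gamma)(2r+q-X_r(x))}}{2-\gamma}\,dx,
\]
where the fraction is extended by continuity to $\gamma=2$. We need the
following facts.
\begin{itemize}
\item[(d)] The events
  $\Omega_q=\{|X_t(x)|<2t+q\text{ for all }t,x\}$ satisfy
  $\P(\Omega_q)\to1$ as $q\to\infty$.
\item[(e)] $Z_r^{q,\gamma}$ is uniformly integrable, and its limit
  satisfies $\E Z_\infty^{q,\gamma}(B)\le2q|B|$.
\item[(f)] On $\Omega_q$ one has
  $Z_\infty^{q,\gamma}=c_\gamma(2-\gamma)^{-1}M_{\sqrt{2\pi}\gamma}$ for
  $\gamma<2$, and $Z_\infty^{q,2}=c_2M_{\alpha_c}$. The constants
  $c_\gamma$ do not depend on $q$ and are bounded away from $0$ and
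  $\infty$.
\end{itemize}
Fact (d) and the case $\gamma=2$ are proved in \cite{DRSV}; see
\cite{JSW,Po} for the identification with the mollified construction.
For $\gamma<2$ the martingale is dominated by a multiple of the
subcritical one. On $\Omega_q$ it is a linear combination of the
exponential martingales with parameters $\gamma$ and $4-\gamma$, and the
latter tends to zero. The factor $c_\gamma$ accounts for the change of
Wick ordering.

\begin{lemma}\label{lm:limit}
  Let $\Lambda$ be admissible. Then $U_{h,\Lambda}$ is finite almost
  surely, and $\|e^{-U_{h,\Lambda}}\|_{L^p(P)}$ is bounded in terms of
  $p<\infty$, $|h|$ and $\Lambda([-1,1])$. The measure $\nu_{h,\Lambda}$
  determines $(h,\Lambda)$. For smooth $g$ one has
  $\ip{\cB_{h,\Lambda}}g\in L^2(\nu_{h,\Lambda})$ and
  \[
    \int\ip{DF}g\,d\nu_{h,\Lambda}
    =\int F\,\ip{A\phi+\cB_{h,\Lambda}}g\,d\nu_{h,\Lambda},
    \qquad F\in\cC.
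  \]
\end{lemma}
\begin{proof}
  Write $U_{h,\Lambda}=U_1+U_2$, where $U_2\ge0$ is the contribution of
  $|\alpha|>1$. By (d)--(f), $U_2$ is finite. For $|\alpha|\le1$,
  $V_\alpha$ is a limit of centered convex functionals with
  $\E|\nabla F|^2\le C$. Hence \eqref{eq:Tal} bounds $e^{-U_1}$ in every
  $L^p$.

  The second derivative of $a\mapsto U_{h,\Lambda}(\phi+a)$ is
  $\int e^{\alpha a}M_\alpha(\T)\,\Lambda(d\alpha)$. By uniqueness of
  Laplace transforms it determines $\Lambda$, and then $h$ is determined
  as well.

  The contribution of $U_1$ to $\ip{\cB_{h,\Lambda}}g$ is in $L^4(P)$,
  and that of $U_2$ is bounded by $CU_2$. This gives square
  integrability. The last identity follows by differentiating at $s=0$
  the Cameron--Martin formula for
  $\E_P[(Fe^{-U_{h,\Lambda}})(\phi+sg)]$. This is legitimate because
  $s\mapsto U_1(\phi+sg)$ is differentiable in $L^2$ and
  $s\mapsto e^{-U_2(\phi+sg)}$ has a uniformly bounded derivative.
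\end{proof}

\section{Local measures of the free field}\label{sec:local}
We prove a stronger form of Theorem~\ref{th:local}, in which additivity
is replaced by subadditivity and finiteness is assumed only with
positive probability. Dyadic squares are half-open, $x_Q$ is the centre
of $Q$, and $3Q$, $5Q$ are the open concentric dilates.

\begin{prop}\label{prop:local}
  For every dyadic square $Q$ let $\xi_Q$ be a measurable function of
  $\phi$ with values in $[0,1]$. Assume that, up to $P$-null sets,
  \begin{itemize}
  \item[\emph{(i)}] $\xi_Q$ is a function of $\phi|_{3Q}$;
  \item[\emph{(ii)}] $\xi_{Q+z}(\phi)=\xi_Q(\phi(\cdot+z))$ whenever
    $Q+z$ is a dyadic square;
  \item[\emph{(iii)}] $\xi_Q$ is at most the sum of $\xi_{Q'}$ over the
    four children $Q'$ of $Q$.
  \end{itemize}
  Let $\sU(Q)\in[0,\infty]$ be the increasing limit, as $k\to\infty$, of
  the sum of $\xi_{Q'}$ over the dyadic $Q'\subset Q$ of side $2^{-k}$.
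  If $P(\sU(\T)<\infty)>0$, there is an admissible $\Lambda$ such that
  $\sU(Q)=\int M_\alpha(Q)\,\Lambda(d\alpha)$ almost surely, for all
  $Q$.
\end{prop}
\begin{proof}
  The statement depends only on the null sets of $P$. We may therefore
  take $\phi=X/\sqrt{2\pi}$ and regard $\xi_Q$ as a function of $X$.

  Let $\LL=\{k\log2:k\ge0\}$. The parameters $r$, $t$, $R$ below belong
  to $\LL$, and $t$ is large. Let $\ell$ be the smallest element of
  $\LL$ with $\ell\ge(\log t)^2$, put $t'=t+\ell$, and let $\cD_t$ be
  the set of dyadic squares of side $e^{-t'}$. For $Q\in\cD_t$ set
  \[
    \|g\|_Q=\sup_{5Q}\bigl(|g|+e^{-t'}|\nabla g|\bigr).
  \]
  We call $Q$ \emph{deep} if $|X_t(x_Q)|\le2t-t^{1/5}$, \emph{tame} if
  $\|X_{t'}-X_t\|_Q\le\ell^2$, and \emph{good} if it is both. For a
  dyadic square $B$, let $S_t(B)$ be the sum of $\xi_Q$ over the good
  $Q\in\cD_t$ contained in $B$. Let $\bar S_R(B)$ be the average of
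  $S_t(B)$ over $t\in\LL\cap[R,2R)$.

  \step1 We show that, almost surely,
  \begin{equation}\label{eq:cesaro}
    \bar S_R(B)\longrightarrow\sU(B)\quad\text{in }[0,\infty]
    \text{ as }R\to\infty.
  \end{equation}
  Let $Q_t(x)$ be the square of $\cD_t$ containing $x$. We claim that,
  almost surely, the number of $t\in[R,2R)$ for which $Q_t(x)$ is not
  good is $o(R)$, uniformly in $x$. It suffices to consider the
  $e^{6R}$ centres $x$ of the dyadic squares of side $e^{-3R}$.

  For $r\in\LL$ put $Y_r=X_{r+\log2}-X_r$, and let $\Gamma_r(x)$ be the
  supremum of $|Y_r|+e^{-r}|\nabla Y_r|$ over the ball of radius
  $10e^{-r}$ around $x$. For fixed $x$ these variables are independent,
  and $\E e^{\Gamma_r(x)}\le C$ by scaling. By a union bound and the
  Borel--Cantelli lemma, $\sum_{r\le3R}\Gamma_r(x)\le CR$ for all
  centres $x$ and all large $R$. Since
  $\|X_{t'}-X_t\|_{Q_t(x)}\le\sum_{t\le r<t'}\Gamma_r(x)$, the sum of
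  these norms over $t\in[R,2R)$ is at most $CR(\log R)^2$. So at most
  $CR/(\log R)^2$ of the squares $Q_t(x)$ are not tame.

  Almost surely, $\Omega_q$ occurs for some $q$, and
  $\sup|\nabla X_t|\le te^t$ for all large $t$. Suppose that $R$ is
  large and that $Q_t(x)$ is not deep for $2\varepsilon R$ values of
  $t\in[R,2R)$. By symmetry we may assume that $X_t$ is positive at the
  centre for half of them. Let $\tau$ be the last of these, and $z$ the
  centre of $Q_\tau(x)$. Then $|2t-X_t(z)|\le2R^{1/5}$ for at least
  $\varepsilon R$ values $t\le\tau$, including $t=\tau$. For given
  $\tau$ and $z$, Girsanov's theorem bounds the probability of this
  event by
  \[
    e^{-2\tau+4R^{1/5}}\,\P(N\ge\varepsilon R),
  \]
  where $N$ counts the times in $\LL\cap[0,2R]$ at which a Brownian
  motion lies in $[-2R^{1/5},2R^{1/5}]$. From any starting point
  $\E N\le CR^{7/10}$. The Markov property then gives
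  $\P(N\ge\varepsilon R)\le2\exp(-c\varepsilon R^{3/10})$. For each
  $\tau$ there are at most $e^{2\tau+C(\log R)^2}$ choices of $z$. The
  total probability is summable in $R$, and the claim follows.

  Clearly $\bar S_R(B)\le\sU(B)$. By (iii) we can distribute the mass
  $\xi_B$ among the descendants of $B$, one generation at a time, so
  that each $Q$ receives at most $\xi_Q$. On every line of descent a
  fraction $1-o(1)$ of the scales $t\in[R,2R)$ is good. Hence
  $\liminf\bar S_R(B)\ge\xi_B$. Applying this to all descendants of $B$
  of a given generation and summing, we obtain \eqref{eq:cesaro}.

  \step2 We compute conditional expectations. For $Q\in\cD_t$ and smooth
  $g$ put $\theta_Q(g)=\E\,\xi_Q(g+X-X_{t'})$. This depends only on
  $g|_{3Q}$. By \eqref{eq:CM} and a cutoff, $g|_{3Q}$ has an extension
  whose Cameron--Martin norm for $X-X_{t'}$ is at most $C\|g\|_Q$. The
  Cameron--Martin formula yields
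  \begin{align}
    \theta_Q(g_1)^2&\le e^{C\|g_1-g_2\|_Q^2}\,\theta_Q(g_2),
    \label{eq:CM1}\\
    |\theta_Q(g_1)-\theta_Q(g_2)|&\le Ct^{-1}\theta_Q(g_2)+Ce^{-t^2/4}
    \qquad\text{if }\|g_1-g_2\|_Q\le t^{-2}.\label{eq:CM2}
  \end{align}
  The first bound is the Cauchy--Schwarz inequality together with
  $\xi_Q^2\le\xi_Q$. For the second, write the density as
  $e^{\eta\mathcal N-\eta^2/2}$, with $\mathcal N$ standard normal and
  $\eta\le Ct^{-2}$, and distinguish whether $|\mathcal N|\le t$.

  Call an error \emph{negligible} if it is bounded by $e^{Ct}$ and has
  $L^1$ norm $O(e^{-ct^2})$. Such errors remain negligible when summed
  over all pairs of squares. The variable $\|X_t-X_t(x_Q)\|_Q$ is a
  Gaussian seminorm of mean $O(e^{-\ell})$, so it exceeds $t^{-2}$ with
  probability $O(e^{-t^2})$. Define
  \[
    v_t(a)=\E\bigl[\theta_Q(a+X_{t'}-X_t)1_{\{Q\text{ tame}\}}\bigr],
    \qquad a\in\R,
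  \]
  which does not depend on $Q\in\cD_t$, by (ii). Then \eqref{eq:CM2}
  gives, up to a negligible error,
  \begin{equation}\label{eq:vt}
    \E[\xi_Q1_{\{Q\text{ tame}\}}\mid\cF_t]
    =(1+O(1/t))\,v_t(X_t(x_Q)).
  \end{equation}
  Let $\lambda_t$ be the image under $a\mapsto a/t$ of the measure
  \[
    e^{2t'}v_t(a)\,p_t(a)\,(2-a/t)\,1_{[0,2t-t^{1/5}]}(a)\,da,
  \]
  and let $m_t$ be its mass.

  Fix $q>0$; from now on constants may depend on $q$. Let $E_r(x)$ be
  the event that $X_s(x)<2s+q$ for all real $s\in[0,r]$. Put
  \[
    \zeta_Q=\xi_Q\,1_{\{Q\text{ good},\ X_t(x_Q)\ge0\}}\,1_{E_t(x_Q)},
    \qquad S_t^+(B)=\sum_{Q\in\cD_t,\ Q\subset B}\zeta_Q.
  \]
  A Brownian bridge of duration $s$ between $z>0$ and $y>0$ stays
  positive with probability $1-e^{-2zy/s}$. Hence, for $r<t$ and up to a
  negligible error,
  \begin{equation}\label{eq:cond}
    e^{2t'}\,\E[\zeta_Q\mid\cF_r]=(1+O(1/t))\,1_{E_r(x_Q)}
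    \int H_{t,r}(\gamma,X_r(x_Q))\,\lambda_t(d\gamma),
  \end{equation}
  where, with $z=2r+q-b>0$,
  \[
    H_{t,r}(\gamma,b)=\sqrt{\frac t{t-r}}\,
    \exp\Bigl(\gamma b-\frac{\gamma^2r}2-\frac{(b-\gamma r)^2}{2(t-r)}
    \Bigr)\,
    \frac{1-\exp\bigl(-2z\frac{(2-\gamma)t+q}{t-r}\bigr)}{2-\gamma}.
  \]
  On the support of $\lambda_t$ one has $(2-\gamma)t\ge t^{1/5}$. In
  particular $H_{t,0}(\gamma,0)\le C$, so that
  $\E S_t^+(\T)\le C(1+m_t)$. More generally,
  \begin{equation}\label{eq:H}
    H_{t,r}(\gamma,b)\le C(1+r)^{3/2}e^{2r}\bigl(e^{-r/2}+e^{-z/2}\bigr).
  \end{equation}
  Indeed, $t/(t-r)\le C(1+r)$ and
  $\gamma b-\gamma^2r/2=2r-(2-\gamma)^2r/2-\gamma(z-q)$. We bound the
  last fraction in $H_{t,r}$ by $1$ if $\gamma\le1$, and by $4zt/(t-r)$
  if $\gamma\ge1$.

  \step3 We impose a stricter barrier. Let $r_0$ be large, and let
  $\tilde\zeta_Q$ be $\zeta_Q$ multiplied by the indicator of
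  \[
    2r+q-X_r(x_Q)\ge r^{1/20}\qquad\text{for all }r\in\LL\cap[r_0,t).
  \]
  Put $\tilde S_t=\sum_{Q\in\cD_t}\tilde\zeta_Q$. Given $E_t(x_Q)$ and a
  deep value of $X_t(x_Q)$, the process $2s+q-X_s(x_Q)$ is a
  three-dimensional Bessel bridge from $q$ to some $y\ge t^{1/5}$. It
  stochastically dominates the Bessel bridge from $0$ to $y$. At time
  $r$ the latter is the norm of a Gaussian vector in $\R^3$ with mean of
  length $yr/t$ and covariance $r(t-r)/t$ times the identity. The
  probability that it is less than $r^{1/20}$ is therefore at most
  \[
    Cr^{3/20-3/2}\quad(r\le t/2),\qquad
    Ct^{3/20}(t-r)^{-3/2}e^{-ct^{2/5}/(t-r)}\quad(r>t/2).
  \]
  Summing over $r$ and using \eqref{eq:vt}, we get
  \begin{equation}\label{eq:discard}
    \E\bigl[S_t^+(\T)-\tilde S_t\bigr]
    \le C\bigl(r_0^{-1/3}+t^{-1/20}\bigr)(1+m_t).
  \end{equation}

  \step4 We show that $\E\tilde S_t^2\le C(r_0)(1+m_t)^2$. Split the sum
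  of $\E\tilde\zeta_Q\tilde\zeta_{Q'}$ according to
  $d=|x_Q-x_{Q'}|$. Since $\tilde\zeta_{Q'}\le1$, the pairs with
  $d<10e^{-t'}$ contribute at most $C\,\E\tilde S_t$.

  If $10e^{-t'}\le d<2e^{-t}$, the two variables are conditionally
  independent given $\cF_{t'}$. Suppose that $Q'$ is good, that
  $a=X_t(x_{Q'})\ge0$, and that $\|X_t-a\|_{Q'}\le1$; the failure of the
  last condition is negligible. By the definition of $m_t$, there is
  $a'\in[0,2t-t^{1/5}]$ with $|a-a'|\le1$ and
  $e^{2t'}v_t(a')p_t(a')(2-a'/t)\le m_t$. Since
  $p_t(a')\ge ct^{-1/2}e^{-2t+t^{1/5}}$, it follows that
  $v_t(a')\le Ct^2e^{-t^{1/5}}m_t$. Apply \eqref{eq:CM1} with
  $g_1=X_{t'}$ and $g_2=a'+Y$, where $Y$ is an independent copy of
  $X_{t'}-X_t$. Integrating over the event $\|Y\|_{Q'}\le\ell^2$, whose
  probability tends to one, we find
  \[
    \theta_{Q'}(X_{t'})^2\le2e^{C\ell^4}v_t(a'),\qquad\text{hence}\qquad
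    \E[\tilde\zeta_{Q'}\mid\cF_{t'}]\le e^{-t^{1/5}/3}(1+m_t).
  \]
  For each $Q$ there are $O(e^{2\ell})$ such squares $Q'$. These pairs
  therefore contribute at most $C(1+m_t)^2$.

  The remaining pairs satisfy $e^{-r}\le d<2e^{-r}$ for some $r<t$, and
  the two variables are conditionally independent given $\cF_r$. If
  $r\ge r_0$, then $\tilde\zeta_{Q'}$ vanishes unless
  $2r+q-X_r(x_{Q'})\ge r^{1/20}$. So \eqref{eq:cond} and \eqref{eq:H}
  give, up to a negligible error,
  \[
    \E[\tilde\zeta_{Q'}\mid\cF_r]
    \le C(r_0)\,e^{2r-2t'}e^{-r^{1/20}/4}\,m_t.
  \]
  For each $Q$ there are $O(e^{2t'-2r})$ such squares $Q'$, and we can
  sum over $r$. This proves the second moment bound. Together with
  \eqref{eq:discard}, it shows that the variables $S_t^+(\T)/(1+m_t)$
  are uniformly integrable.

  \step5 Fix $r$ and let $t\to\infty$. Then $H_{t,r}(\gamma,b)$
  converges to the density appearing in the definition of
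  $Z_r^{q,\gamma}$, uniformly for $\gamma$ in the support of $\lambda_t$
  and $b$ in compact sets. Almost surely $x\mapsto1_{E_r(x)}$ is
  continuous almost everywhere, so Riemann sums converge. Thus
  \eqref{eq:cond} and uniform integrability give
  \[
    \frac1{1+m_t}\Bigl(\E[S_t^+(B)\mid\cF_r]
    -\int Z_r^{q,\gamma}(B)\,\lambda_t(d\gamma)\Bigr)
    \longrightarrow0\qquad\text{in }L^1.
  \]
  Note that $Z_r^{q,\gamma}(B)$ is bounded and continuous in
  $\gamma\in[0,2]$.

  Suppose that $m_t\to\infty$ along a subsequence. We may assume that
  $\lambda_t/m_t$ converges to a probability measure $\lambda$ on
  $[0,2]$. Since $r$ is arbitrary, uniform integrability and (e) imply
  that $S_t^+(\T)/m_t$ converges weakly in $L^1$ to
  $\int Z_\infty^{q,\gamma}(\T)\,\lambda(d\gamma)$. By (f) this limit is
  positive on $\Omega_q$. But $S_t^+(\T)/m_t\to0$ on
  $\{\sU(\T)<\infty\}$. As $m_t$ does not depend on $q$, this
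  contradicts (d) for large $q$. Hence $m_t$ is bounded.

  Along a subsequence of $R$, the averages of $\lambda_t$ over
  $t\in[R,2R)$ converge to a finite measure $\lambda^+$ on $[0,2]$. As
  above, the averages of $S_t^+(B)$ converge weakly in $L^1$ to
  $\int Z_\infty^{q,\gamma}(B)\,\lambda^+(d\gamma)$. Repeating the
  argument with $-X$ in place of $X$, we obtain sums $S_t^-$ and a
  measure $\lambda^-$. On $\Omega_q$ one has $S_t=S_t^++S_t^-$. By
  \eqref{eq:cesaro} and (f), $\sU(B)=\int M_\alpha(B)\,\Lambda(d\alpha)$
  on $\Omega_q$, where $\Lambda$ is determined by $\lambda^\pm$ and is
  admissible because $\lambda^\pm$ are finite. Finally let
  $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
  Apply the proposition to $\xi_Q=1\wedge\mu(Q)$. The measure
  $\int M_\alpha\,\Lambda(d\alpha)$ has no atoms, so
  $\xi_Q\le\sU(Q)<1$ for all sufficiently small $Q$. For these squares
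  $\xi_Q=\mu(Q)$, and hence $\sU=\mu$.
\end{proof}

\section{Limits of lattice potentials}\label{sec:pot}
We realize $\phi_n\sim P_n$ and $\phi\sim P$ on one probability space,
using the same standard Gaussian variables for the Fourier modes with
$|k|_\infty<n/2$. Then $\phi_n\to\phi$ in $L^2(\Omega;H^{-2})$.
Moreover, $\int\wick{\phi_n^k}\to\int\wick{\phi^k}$ in $L^2$: the
pairings with exponentials of finitely many modes converge, and so do
the squared norms $k!\int G_n^k$.

For uniformly bounded random variables we write
$\Theta_n\rightharpoonup\Theta$ if $\Theta$ is a function of $\phi$ and
$\E\,\Theta_nY\to\E\,\Theta Y$ for every integrable function $Y$ of
$\phi$. Every uniformly bounded sequence has a subsequence converging in
this sense. If in addition $Y_n\to Y$ in $L^1$, then
$\E\,\Theta_nY_n\to\E\,\Theta Y$. By the Cameron--Martin formula,
\begin{equation}\label{eq:shift}
  \Theta_n(\phi_n)\rightharpoonup\Theta(\phi)
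  \quad\Longrightarrow\quad
  \Theta_n(\phi_n+g)\rightharpoonup\Theta(\phi+g)
  \qquad\text{for }g\in C^\infty(\T).
\end{equation}

\subsection{Nonnegative potentials}
The next result does not require convexity.

\begin{prop}\label{prop:pos}
  Let $w_n:\R\to[0,\infty]$ be Borel functions. Along a subsequence,
  $\exp(-\int w_n(\phi_n))\rightharpoonup\Theta$, where either
  $\Theta=0$ or $\Theta=\exp(-\int M_\alpha(\T)\,\Lambda(d\alpha))$ with
  $\Lambda$ admissible.
\end{prop}
\begin{proof}
  Choose a subsequence along which
  $\Theta_{n,B}:=\exp(-\int_Bw_n(\phi_n))\rightharpoonup\Theta_B$ for
  every finite union $B$ of dyadic squares. Linear inequalities pass to
  the limit, so $0\le\Theta_B\le1$ and
  \begin{equation}\label{eq:subadd}
    0\le\Theta_B-\Theta_{B\cup B'}\le1-\Theta_{B'}.
  \end{equation}
  Covariance under dyadic translations also passes to the limit.

  \step1 The variable $\Theta_B$ is a function of $\phi|_O$ for every
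  open $O\supset\overline B$. Indeed, by \eqref{eq:shift} it is
  invariant under the shifts $g\in C_c^\infty(\T\setminus\overline B)$.
  It is therefore measurable with respect to the Gaussian variables that
  are invariant under these shifts. These are the $\ip\phi f$ with
  $f\in H^{-1}$ supported in $\overline B$, and mollification shows that
  they are functions of $\phi|_O$.

  \step2 If $B$ and $B'$ are at distance $d>0$, then
  $\Theta_{B\cup B'}=\Theta_B\Theta_{B'}$. To see this, put
  $\kappa_d=\kappa(\cdot/d)$, with $\kappa$ as in \S\ref{ssec:gmc}. Let
  $P_n'$ and $P'$ be the centered Gaussian measures with covariance
  kernels $\kappa_dG_n$ and $\kappa_dG$. The function
  $\hat G_n(k)=(1+4n^2\sum_i\sin^2(\pi k_i/n))^{-1}$, $k\in\R^2$,
  satisfies $|\nabla^2\hat G_n|\le C\hat G_n^2$ and
  $\hat G_n(k+p)\le C(1+|p|^2)\hat G_n(k)$. Also, $\hat\kappa_d$ is a
  symmetric, rapidly decaying probability distribution on $\mathbb Z^2$.
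  Taylor's formula gives
  \[
    \hat\kappa_d(0)\le\frac{\hat\kappa_d*\hat G_n(k)}{\hat G_n(k)}
    =1+O(\hat G_n(k)),
  \]
  uniformly in $n$. Since $\hat G_n(k)\le C(1+|k|^2)^{-1}$ for
  $|k|_\infty\le n/2$, the high modes contribute uniformly little to the
  Hellinger distance of $P_n'$ and $P_n$. It follows that
  $(dP_n'/dP_n)(\phi_n)\to(dP'/dP)(\phi)>0$ in $L^1$.

  Consequently
  $\E_{P_n'}\Theta_{n,B}(\cdot+g)\to\E_{P'}\Theta_B(\cdot+g)$ for smooth
  $g$, and likewise for $B'$ and $B\cup B'$. The variables
  $\Theta_{n,B}(\cdot+g)$ and $\Theta_{n,B'}(\cdot+g)$ are independent
  under $P_n'$. By Step 1, their limits are independent under $P'$.
  Hence $\E_{P'}(\Theta_{B\cup B'}-\Theta_B\Theta_{B'})(\cdot+g)=0$ for
  all smooth $g$. The Cameron--Martin densities are total in $L^2(P')$,
  and the claim follows.

  \step3 The variables $\xi_Q=1-\Theta_Q$ satisfy (i)--(iii) of
  Proposition~\ref{prop:local}. The squares of a given generation split
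  into four families of mutually separated squares. Step 2 and
  $1-x\le-\log x$ then give $\sU(\T)\le-4\log\Theta_\T$. So, unless
  $\Theta_\T=0$ almost surely, $\sU=\int M_\alpha\,\Lambda(d\alpha)$.

  By (d)--(f) this measure does not charge the boundaries of dyadic
  squares, and $1-\Theta_B\le\sU(B)$ by \eqref{eq:subadd}. Remove a thin
  dyadic frame from each square of a given generation, apply Step 2, and
  let the width of the frames tend to zero. By \eqref{eq:subadd} we
  obtain $\Theta_\T=\prod_Q(1-\xi_Q)$. As the generation increases,
  $\sum_Q\xi_Q\to\sU(\T)$, and $\max_Q\xi_Q\to0$ because $\sU$ has no
  atoms. Thus $\Theta_\T=e^{-\sU(\T)}$.
\end{proof}

A convex potential that acts only at large heights cannot produce a
Lebesgue component. This is a consequence of the following estimate.

\begin{lemma}\label{lm:tight}
  Let $0<\delta\le1$. There is $\varepsilon_0\in(0,1/4)$ with the
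  following property for all large $n$. Let $w$ be convex, with
  Lipschitz derivative, and zero on $(-\infty,\delta T]$. Put
  $z(a)=\E\exp(-\int w(\phi_n-a))$. If $z(0)\ge1-\varepsilon_0$, then
  $1-z(a)\le\varepsilon_0e^{-\delta a/2}$ for all $a\ge0$.
\end{lemma}
\begin{proof}
  Fix $a\ge0$. Let $U=\int w(\phi-a)$ and $\mu\propto e^{-U}P_n$, and
  let $m$ be the function in (c) for $\mu$. We have
  $z'(a)=z(a)\,\E_\mu w'(\phi(0)-a)$. Differentiating again by the
  Cameron--Martin formula, and using that $m$ is nondecreasing, we get
  \[
    z''(a)=-z(a)\,\E_\mu\bigl[m(\phi(0))\,w'(\phi(0)-a)\bigr]
    \le-m(\delta T)\,z'(a).
  \]
  Let $\mu^\delta\propto e^{\delta\phi(0)}\mu$. Gaussian integration by
  parts and $w'\ge0$ give $\E_{\mu^\delta}\phi(0)\le\delta T$. So, by
  \eqref{eq:mconc} and translation invariance,
  \[
    m(\delta T)+T^{-1/2}\ge\E_{\mu^\delta}\bar\phi
    =\frac{\E_{P_n}[\bar\phi Ne^{-U}]}{\E_{P_n}[Ne^{-U}]},\qquad
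    N:=\int e^{\delta\phi-\delta^2T/2}.
  \]
  Under $P_n$ we have $\E N=1$, $\E\bar\phi N=\delta$,
  $\E N^2=\int e^{\delta^2G_n}\le C$ and
  $\E(1-e^{-U})\le\varepsilon_0$. By H\"older's inequality the numerator
  is at least $\delta-C\varepsilon_0^{1/4}$, while the denominator is at
  most $1$. Hence $m(\delta T)\ge\delta/2$ for small $\varepsilon_0$ and
  large $n$. Integrating $z''\le-\delta z'/2$ over $[a,\infty)$ gives
  $z'\ge\delta(1-z)/2$, and the result follows.
\end{proof}

\subsection{Potentials that are affine at large heights}
\begin{lemma}\label{lm:bulk}
  Let $b_n$ be nondecreasing, and constant on $(-\infty,-T)$ and on
  $(T,\infty)$. Let $\Lambda_n$ be the image of $p_T(s)\,db_n(s)$ under
  $s\mapsto s/T$. Assume that $\Lambda_n$ converges weakly to a finite
  measure $\Lambda$ on $[-1,1]$ and that $h_n:=\int b_np_T\to h$. Let
  $w_n$ be the primitive of $b_n$ with $\int w_np_T=0$, and
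  $U_n=\int w_n(\phi_n)$. Then $U_n\to U_{h,\Lambda}$ in $L^2$, and
  $e^{-U_n}\to e^{-U_{h,\Lambda}}$ in $L^p$ for every $p<\infty$.
\end{lemma}
\begin{proof}
  In terms of the monic Hermite polynomials $\mathrm{He}_k$,
  \[
    U_n=h_n\bar\phi_n+\sum_{k\ge2}\frac{c_{k,n}}{k!}\int\wick{\phi_n^k},
    \qquad
    c_{k+2,n}=\int T^{-k/2}\mathrm{He}_k(\alpha\sqrt T)\,
    \Lambda_n(d\alpha).
  \]
  For each $k$, $c_{k+2,n}\to\int\alpha^k\,\Lambda(d\alpha)$. In view of
  \eqref{eq:Vseries}, it remains to bound the tail of the series. Put
  $\Gamma_n(g)=\sum_{k\ge2}c_{k,n}^2g^k/k!$. For $0\le g<T$ and
  $\rho=g/T$, Mehler's formula gives
  \[
    \Gamma_n''(g)=\iint\frac1{\sqrt{1-\rho^2}}
    \exp\Bigl(T\,\frac{2\rho\alpha\alpha'-\rho^2(\alpha^2+\alpha'^2)}
    {2(1-\rho^2)}\Bigr)\Lambda_n(d\alpha)\Lambda_n(d\alpha')
    \le\frac{Ce^g}{\sqrt{1-g/T}}.
  \]
  Hence $\Gamma_n'(g)\le Cge^g$ and $\Gamma_n(g)\le Cg^2e^g$ on $[0,T]$.
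  The squared $L^2$ norm of the terms with $k\ge K$ is
  \[
    \int\sum_{k\ge K}\frac{c_{k,n}^2}{k!}G_n^k
    \le2^{-K}\int_{\{G_n\le T/2\}}\Gamma_n(2G_n)
    +\int_{\{G_n>T/2\}}\Gamma_n(G_n)\le C\bigl(2^{-K}+e^{-T/2}\bigr),
  \]
  because $\int G_n^2e^{2G_n}\le C$. This proves convergence in $L^2$.
  Finally, $U_n$ is convex and
  $\E|\nabla U_n|^2=h_n^2+\int G_n\Gamma_n'(G_n)\le C$. By
  \eqref{eq:Tal}, $e^{-U_n}$ is bounded in every $L^p$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}
In this section $\beta=\beta_n$ is smooth with bounded derivatives,
expectations refer to $\nu_n$, and $\E\phi(0)=0$. We set
$\chi_n=\Var\bar\phi$. By (b) and the Schur test, $\chi_n\le1$ and
\begin{equation}\label{eq:schur}
  \Var\ip\phi g\le\chi_n\ip gg.
\end{equation}
So the limit is trivial if $\chi_n\to0$. In the opposite case we obtain
bounds on $\beta$. Given $\delta>0$, write
$\beta=\beta^0+\beta^++\beta^-$, where
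\[
  \beta^0(s)=\beta\bigl((s\wedge\delta T)\vee(-\delta T)\bigr),\qquad
  \beta^\pm=(\beta-\beta^0)1_{\{\pm s>0\}}.
\]
All three functions are nondecreasing, and $\beta^-\le0\le\beta^+$.

\begin{prop}\label{prop:apriori}
  For every $\chi>0$ there are $\delta\in(0,1/8]$, $C$ and $n_0$ such
  that, if $n\ge n_0$ and $\chi_n\ge\chi$, then
  \begin{equation}\label{eq:apriori}
    \E(\beta^+-\beta^-)(\phi(0))\le C,\qquad
    \int_{-\delta T}^{\delta T}\beta'p_T\le C,\qquad
    \Bigl|\int\beta^0p_T\Bigr|\le C.
  \end{equation}
\end{prop}
\begin{proof}
  The hypotheses are invariant under $\phi\mapsto-\phi$, so each
  one-sided estimate below has a mirror image. Let $\varrho=e^{-\psi}$
  be the density of $\phi(0)$. By Pr\'ekopa's theorem,
  $\varrho=p_Te^{-v}$ with $v$ convex. Put
  $L(\alpha)=\log\E e^{\alpha\phi(0)}$ and
  $N_\alpha(x)=e^{\alpha\phi(x)-L(\alpha)}$. By (b), $0\le L''\le T$.
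  Integration by parts in the constant direction gives
  \begin{equation}\label{eq:SD}
    \E\beta(\phi(0))=0,\qquad
    \E\bigl[\bar\phi\,\beta(\phi(0))\bigr]=1-\chi_n.
  \end{equation}

  \step1 We bound from below the function $m$ of (c). Let
  $0\le\alpha\le1$. Integrating (b) with respect to the tilts at two
  points gives
  $0\le\Cov(N_\alpha(0),N_\alpha(x))\le e^{\alpha^2G_n(x)}-1$. Let
  $\sigma_k^2$ be the variance of the $k$-th Fourier coefficient of
  $N_\alpha$. Parseval's identity gives
  $\sum_k\sigma_k^4\le\int(e^{\alpha^2G_n}-1)^2\le C\alpha^4$. By
  H\"older's inequality,
  \begin{equation}\label{eq:sigma}
    \sum_k\hat G_n(k)\sigma_k^2\le C\alpha^2,\qquad
    \sum_k\hat G_n(k)\sigma_k\le C.
  \end{equation}
  The function $\omega=\cA^{-1}1$ satisfies $\E\bar\omega=\chi_n$ and
  $\E\ip{A_n\omega}\omega\le\chi_n$. So (a) and \eqref{eq:sigma} yield
  \[
    \E[\bar\phi\,N_\alpha(0)]=\alpha\,\E\ip{N_\alpha}\omega
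    =\alpha\chi_n+\alpha\,\E\ip{N_\alpha-1}\omega
    \ge\alpha\chi-C\alpha^2\ge\frac{\alpha\chi}2
  \]
  for $\alpha\le\alpha_0$, where $\alpha_0\in(0,1]$ depends only on
  $\chi$. By \eqref{eq:mconc}, $m(L'(\alpha))\ge\alpha\chi/2-T^{-1/2}$
  and $|m(0)|\le T^{-1/2}$. Since $0\le L'(\alpha)\le\alpha T$ and
  $0\le m'\le1/T$, we deduce
  \begin{equation}\label{eq:mlow}
    m(\alpha T)\ge\frac{\alpha\chi}2-T^{-1/2},\qquad
    L'(\alpha)\ge\frac{\alpha\chi T}2-2\sqrt T,
    \qquad0\le\alpha\le\alpha_0.
  \end{equation}

  Set $\delta=\alpha_0\chi/8$. The density
  $e^{\alpha s-L(\alpha)}\varrho(s)$ is unimodal, with mean $L'(\alpha)$
  and variance at most $T$. Its mode, which is the point where
  $\psi'=\alpha$, therefore lies within $\sqrt{3T}$ of $L'(\alpha)$.
  Thus $\psi'(s)\le\alpha$ for $s\le\alpha\chi T/2-4\sqrt T$. Together
  with its mirror image, this gives
  \begin{equation}\label{eq:psi}
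    |\psi'(s)|\le C\bigl(|s|+\sqrt T\bigr)/T,\qquad|s|\le2\delta T.
  \end{equation}

  \step2 Put $I(s)=\int_s^\infty m\varrho$. Since $m$ is nondecreasing
  and $\int m\varrho=0$, the function $I$ is nonnegative and unimodal.
  By \eqref{eq:SD},
  \[
    \int\beta'I=\int\beta m\varrho\le1.
  \]
  Let $s_0=4\sqrt T/\chi$. For $s_0\le s\le\delta T$, \eqref{eq:mlow}
  gives $m(s)\ge\chi s/4T$. Then \eqref{eq:psi} gives
  $I(s)\ge m(s)\int_s^{s+T/s}\varrho\ge c\varrho(s)$. The same holds on
  $[-\delta T,-s_0]$. By unimodality and \eqref{eq:psi} it holds on
  $[-s_0,s_0]$ too. For $s\ge\delta T$ we have
  $I(s)\ge c\int_s^\infty\varrho$, and symmetrically for
  $s\le-\delta T$. Therefore
  \begin{equation}\label{eq:undernu}
    \E(\beta^0)'(\phi(0))\le C,\qquad
    \E(\beta^+-\beta^-)(\phi(0))\le C,\qquad
    |\E\beta^0(\phi(0))|\le C,
  \end{equation}
  where the last bound follows from the second and \eqref{eq:SD}. This
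  proves the first estimate in \eqref{eq:apriori}. For the other two we
  must replace $\varrho$ by $p_T$.

  \step3 We show that $L'(\alpha)\ge\alpha T-C$ for $0\le\alpha\le1$.
  Integration by parts in the direction $G_n$ and translation invariance
  give
  \[
    \alpha T-L'(\alpha)=\E\ip{G_n*N_\alpha}{\beta(\phi)}.
  \]
  The contribution of $\beta^-$ is nonpositive. Since
  $\cA\ge(\beta^0)'(\phi)$ as operators, (a) gives
  $\Var\ip{\beta^0(\phi)}g\le\E\int(\beta^0)'(\phi)g^2\le C\ip gg$.
  Expanding in Fourier series and using \eqref{eq:sigma} and
  \eqref{eq:undernu}, we see that the contribution of $\beta^0$ is
  bounded.

  For $\beta^+$ let $F=\max_xG_n*N_\alpha(x)$. Then $\E F\le C$ by
  \eqref{eq:sigma}. Moreover $DF\ge0$, $\int DF=\alpha F$, and
  $0\le\cA^{-1}(\beta^+)'(\phi)\le1$ by (a). So the contribution of
  $\beta^+$ is at most
  \[
    \E F\;\E\beta^+(\phi(0))+\Cov\Bigl(F,\int\beta^+(\phi)\Bigr)
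    \le C+\alpha\,\E F\le C.
  \]

  \step4 By Step 3, $L(1)\ge T/2-C$ and $|L'(1)-T|\le C$. The density
  \[
    e^{s-L(1)}\varrho(s)=e^{T/2-L(1)}p_T(s-T)e^{-v(s)}
    \le CT^{-1/2}e^{-v(s)}
  \]
  has variance at most $T$, so it gives mass at least $1/2$ to
  $[T-3\sqrt T,T+3\sqrt T]$. Hence $v\le C$ at some point of this
  interval, and likewise near $-T$. By convexity $v\le C$ on
  $[-T/2,T/2]$, and \eqref{eq:undernu} gives the second estimate in
  \eqref{eq:apriori}.

  Since $\int\varrho=1$, we have $v\ge-C$ somewhere in
  $[-\sqrt T,\sqrt T]$. Convexity then yields a constant $K$ with
  $|v'|\le K/T$ on $J=[-T/4,T/4]$. So, on $J$, the ratio
  $\varrho/p_T(\cdot-K)$ is nonincreasing and $\varrho/p_T(\cdot+K)$ is
  nondecreasing. After conditioning on $J$, the law $\varrho$ is thus
  stochastically between the normal laws $p_T(\cdot\pm K)$. All three
  laws give mass $O(e^{-T/40})$ to the complement of $J$, because
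  $L(\alpha)\le\alpha^2T/2$. It follows that
  \[
    \Bigl|\int_s^\infty(\varrho-p_T)\Bigr|
    \le\int_{s-K}^{s+K}p_T+Ce^{-T/40}\le Cp_T(s),\qquad|s|\le\delta T.
  \]
  Integrating against $\beta'$ gives
  $|\int\beta^0(\varrho-p_T)|\le C$. With \eqref{eq:undernu}, this is
  the third estimate.
\end{proof}

\section{Proof of the main result}\label{sec:pf}
We first reduce the convergence of the dynamics to that of the invariant
measures. Results of this kind are due to Zambotti \cite{Za} and to
Ambrosio, Savar\'e and Zambotti \cite{ASZ}, for measures carried by the
Hilbert space that defines the noise. Our measures are not carried by
$L^2$, so we give a proof. It uses the contraction property of
conditioning on a Gaussian observation, which appears in \cite{KP}.

\begin{prop}\label{prop:dyn}
  The laws of $u_n$ are tight on $C([0,\infty);H^{-2})$. If
  $\nu_n\to\nu_{h,\Lambda}$ weakly along a subsequence, then
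  $u_n\to u_{h,\Lambda}$ in law along that subsequence.
\end{prop}
\begin{proof}
  Let $e$ be a normalized real Fourier mode. By \eqref{eq:schur}, which
  extends to all graphs by approximation, and by Assumption B,
  $\E\ip{u_n(t)}e^2\le C$. By the Lyons--Zheng decomposition \cite{LZ},
  $\ip{u_n(t)-u_n(s)}e$ is the half sum of two centered Gaussian
  variables of variance at most $C|t-s|$. Hence
  $\E\|u_n(0)\|_{H^{-3/2}}^2\le C$ and
  $\E\|u_n(t)-u_n(s)\|_{H^{-3/2}}^4\le C|t-s|^2$. This gives tightness.

  Write $\nu=\nu_{h,\Lambda}$. Let $\cE_n$, $\cE$ be the Dirichlet forms
  of the processes and $\cL_n$, $\cL$ their generators. Say that
  $F_n\in L^2(\nu_n)$ converges strongly to $F\in L^2(\nu)$ if
  $\|F_n-V\|_{L^2(\nu_n)}\to\|F-V\|_{L^2(\nu)}$ for all $V\in\cC$. Fix
  $F\in\cC$. The function $R_n=(1-\cL_n)^{-1}F$ is bounded by $\sup|F|$
  and minimizes
  \[
    J_n(V)=\cE_n(V)+\|V-F\|_{L^2(\nu_n)}^2.
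  \]
  Define $R$ and $J$ in the same way for $\nu$. Since $J_n(V)\to J(V)$
  for $V\in\cC$, we have $\limsup J_n(R_n)\le J(R)$.

  For the opposite inequality, let $\Pi$ be the projection on the modes
  $|k|\le K$. Let $\zeta$ be an independent standard Gaussian vector in
  its range, and put $Y=\Pi\phi+K^{-1}\zeta$, with $\phi\sim\nu_n$ and
  $n$ large. The conditional law of $\phi$ given $Y$ is log-concave with
  respect to a Gaussian measure of precision $A_n+K^2\Pi\ge K^2$. By the
  Brascamp--Lieb inequality its Poincar\'e constant is at most $K^{-2}$.
  So $r_n(y)=\E[R_n\mid Y=y]$ satisfies
  \[
    \E|r_n(Y)-R_n|^2\le K^{-2}\cE_n(R_n),\qquad
    |\nabla r_n(Y)|^2=K^4|\Cov(R_n,\Pi\phi\mid Y)|^2
    \le\E\bigl[\|DR_n\|^2\bigm|Y\bigr].
  \]
  Define $V_n(\phi)=\E_\zeta\,r_n(\Pi\phi+K^{-1}\zeta)$. Jensen's
  inequality gives $J_n(V_n)\le J_n(R_n)+C/K$. For fixed $K$, the $V_n$
  are functions of finitely many variables, with all derivatives bounded
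  uniformly in $n$. So every subsequence has a further one along which
  $J_n(V_n)\to J(V)$ for some $V\in\cC$. Letting $K\to\infty$, we
  conclude that $J_n(R_n)\to J(R)$.

  Now $\|R_n-V\|_{L^2(\nu_n)}^2\le J_n(V)-J_n(R_n)\to J(V)-J(R)$ for
  every $V\in\cC$. Choosing $V$ close to $R$ in the form norm shows that
  $R_n\to R$ strongly. By density and contractivity, the resolvents
  preserve strong convergence. By the Weierstrass theorem and the
  spectral theorem, so do the semigroups. Multiplication by an element
  of $\cC$ also preserves it. Hence the finite-dimensional distributions
  converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  By Proposition~\ref{prop:dyn} and stationarity, it suffices to
  identify the weak limit points of $\nu_n$.

  \step1 For fixed $n$, approximate $\beta_n$ by mollifications of its
  Yosida approximations. The corresponding Gibbs measures converge in
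  total variation, and their means converge. So we may assume that
  $\beta_n$ is smooth with bounded derivatives. The translate of
  $\nu_{h,\Lambda}$ by a constant $a$ is $\nu_{h',\Lambda'}$ for some
  $h'$, with $\Lambda'(d\alpha)=e^{-\alpha a}\Lambda(d\alpha)$. So we
  may also assume that $\nu_n$ is centered.

  Consider a convergent subsequence. If $\liminf\chi_n=0$, its limit is
  the Dirac mass at $0$, by \eqref{eq:schur}. Otherwise
  Proposition~\ref{prop:apriori} applies. Let $j_n^0$ be the primitive
  of $\beta_n^0$ with $\int j_n^0p_T=0$, and let $j_n^\pm\ge0$ be the
  primitives of $\beta_n^\pm$ that vanish at $0$. In the coupling of
  Section~\ref{sec:pot} put
  \[
    U_n^0=\int j_n^0(\phi_n),\qquad
    U_n^\pm(a)=\int j_n^\pm(\phi_n\mp a).
  \]
  By \eqref{eq:apriori} and Lemma~\ref{lm:bulk}, along a subsequence
  $U_n^0\to U_{h^0,\Lambda^0}$ in $L^2$, and $e^{-U_n^0}$ converges in
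  every $L^p$.

  \step2 We show that the partition function is bounded below. Let
  \[
    \mathcal Z_n(a)=\E\,e^{-U_n^0-U_n^+(a)-U_n^-(a)},\qquad
    z_n^\pm(a)=\E\,e^{-U_n^\pm(a)}.
  \]
  By Pr\'ekopa's theorem $\log\mathcal Z_n$ is concave. Its derivative
  at $0$ is $\E_{\nu_n}(\beta_n^+-\beta_n^-)(\phi(0))\le C$. Hence
  \begin{equation}\label{eq:Zlip}
    \mathcal Z_n(a-b)\ge e^{-Cb}\mathcal Z_n(a),\qquad0\le b\le a.
  \end{equation}
  Let $\varepsilon_0$ be given by Lemma~\ref{lm:tight}, and let $s_n$ be
  the smallest $a\ge0$ with $\min_\pm z_n^\pm(a)\ge1-\varepsilon_0$.
  Since $U_n^0$ is bounded in $L^2$ and $\varepsilon_0<1/4$, we have
  $\mathcal Z_n(s_n)\ge c$. By \eqref{eq:Zlip} it suffices to prove that
  $s_n$ is bounded.

  Suppose that $s_n\to\infty$ along a subsequence. By symmetry we may
  assume that $z_n^+(s_n)=1-\varepsilon_0$. Apply
  Proposition~\ref{prop:pos} and \eqref{eq:shift} to
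  $w_n=j_n^+(\cdot-s_n)$. This gives an admissible $\Lambda'\ne0$ such
  that, along a further subsequence,
  \[
    z_n^+(s_n+b)\longrightarrow z(b)
    :=\E\exp\Bigl(-\int e^{-\alpha b}M_\alpha(\T)\,\Lambda'(d\alpha)
    \Bigr),\qquad b\in\R.
  \]
  By Lemma~\ref{lm:tight}, $z(b)\to1$ as $b\to\infty$, so $\Lambda'$ is
  carried by $(0,\alpha_c]$. On the other hand,
  $\mathcal Z_n\le C(z_n^+)^{1/2}$ by the Cauchy--Schwarz inequality. So
  \eqref{eq:Zlip} gives
  \begin{equation}\label{eq:zlow}
    z(-b)\ge ce^{-Cb},\qquad b\ge0.
  \end{equation}
  Choose a set $I$ with $\Lambda'(I)>0$ that is either $\{\alpha_c\}$ or
  a compact subinterval of $(0,\alpha_c)$. Put $\alpha_1=\min I$ and
  $Y=\int_IM_\alpha(\T)\,\Lambda'(d\alpha)\in(0,\infty)$. By the
  definition of $M_\alpha$, $\log Y$ is a limit in probability of
  continuous convex functions of $\phi$. Their quartiles are bounded, so
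  Ehrhard's inequality gives $\P(Y<e^{-s})\le Ce^{-cs^2}$ for $s\ge0$.
  Therefore
  \[
    z(-b)\le\E\exp(-e^{\alpha_1b}Y)
    \le\exp(-e^{\alpha_1b/2})+Ce^{-cb^2},
  \]
  which contradicts \eqref{eq:zlow}. Thus $\mathcal Z_n(0)\ge c$.

  \step3 Apply Proposition~\ref{prop:pos} to $w_n=j_n^++j_n^-$. By
  Step 2 the limit $\Theta$ is not zero, so
  $\Theta=\exp(-\int M_\alpha(\T)\,\Lambda^1(d\alpha))$ with $\Lambda^1$
  admissible. For bounded continuous $F$,
  \[
    \int F\,d\nu_n
    =\frac{\E\bigl[F(\phi_n)e^{-U_n^0}e^{-\int w_n(\phi_n)}\bigr]}
    {\mathcal Z_n(0)}\longrightarrow
    \frac{\E[F(\phi)e^{-U_{h^0,\Lambda^0}}\Theta]}
    {\E[e^{-U_{h^0,\Lambda^0}}\Theta]}.
  \]
  The limit is $\int F\,d\nu_{h,\Lambda}$, where
  $\Lambda=\Lambda^0+\alpha^2\Lambda^1$ and
  $h=h^0+\int_{[-1,1]}\alpha\,\Lambda^1(d\alpha)$. This proves the first
  part of the theorem.

  \step4 For the converse, let $\mathscr K$ be the set of weak limits of
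  $\nu_n$, along the full sequence, over all choices of $(\beta_n)$. A
  diagonal argument shows that $\mathscr K$ is weakly closed. Assumption
  B holds automatically for a convergent sequence, because
  $\Var\bar\phi\le1$.

  For $|\alpha|<\alpha_c$ one has
  $\int e^{\alpha\phi_n-\alpha^2T/2}\to M_\alpha(\T)$ in $L^1$. This
  follows from Shamov's approximation theorem \cite{Sh}: the fields and
  their covariance kernels converge, and the masses are uniformly
  integrable by Kahane's inequality and the upper bound on $G_n$. Taking
  for $j_n$ a linear function plus a positive combination of such
  exponentials, we get $\nu_{h,\Lambda}\in\mathscr K$ whenever $\Lambda$
  has finite support in $\{0<|\alpha|<\alpha_c\}$.

  A general $U_{h,\Lambda}$ is a limit in probability of potentials of
  this kind, with the same $h$ and with bounded mass on $[-1,1]$.
  Indeed, first restrict $\Lambda$ to the two endpoints and a compact
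  subinterval of $(-\alpha_c,\alpha_c)$. Then discretize it and
  approximate the critical atoms, using the continuity properties
  recalled in \S\ref{ssec:gmc}. By the $L^p$ bound of
  Lemma~\ref{lm:limit} the corresponding measures converge, so
  $\nu_{h,\Lambda}\in\mathscr K$. The same lemma shows that different
  pairs give different laws.
\end{proof}

\end{document}
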